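\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}

\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\Q{{\bf Q}}
\def\P{{\bf P}}
\def\F{{\bf F}}
\def\LG{{\bf L}}
\def\cD{\mathscr{D}}
\def\cO{\mathscr{O}}
\def\cU{\mathscr{U}}
\def\Us{\mathscr{U}^{\rm sim}}
\def\gp{\mathfrak{p}}
\def\gW{\mathfrak{W}}
\def\sT{\mathsf{T}}
\def\tS{\widetilde\Sigma}
\def\dra{\dashrightarrow}
\def\isom{\simeq}
\def\moins{\smallsetminus}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{ques}[lemm]{Question}

\begin{document}
\title[Periods of singular Fano fourfolds]{Periods of singular Fano fourfolds of degree 10 and index 2}
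\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gushel--Mukai fourfolds, period map, simple singularities, root systems, EPW sextics, lattices.}

\begin{abstract}
We study the period map of (complex) prime Fano fourfolds of degree 10 and index 2 when they acquire singularities. It extends to the fourfolds with simple singularities, and to no other fourfold with isolated hypersurface singularities. The image of the extended map is exactly the complement of the special loci of discriminants 2 and 4, and the singularities of a fourfold are given by the root system of its period point.

This yields a lattice-theoretic characterization of the possible configurations of simple singularities. In particular, a given simple singularity occurs if and only if its Milnor number is at most 20.
\end{abstract}

\maketitle

\section{Introduction}

Which Hodge structures come from cubic hypersurfaces in $\P^5$? The answer, due to Laza and Looijenga (\cite{laza}, \cite{loo}), takes its best form once singular cubics are allowed: the period map extends to cubic fourfolds with simple (or ADE) singularities, and their periods fill the complement of a single hypersurface in the period domain.

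This article treats the same question for prime Fano fourfolds of degree 10 and index 2, now called Gushel--Mukai fourfolds. Debarre, Iliev, and Manivel proved that their period map dominates a 20-dimensional arithmetic quotient $\cD$ and that its image meets all special loci $\cD_d$ with $d\ge10$ (\cite{dim}, Theorems 4.4 and 8.1). They found that nodal fourfolds dominate $\cD_8$, and asked whether the periods of smooth fourfolds fill the complement of $\cD_2\cup\cD_4\cup\cD_8$ (\cite{dim}, \S7.6 and Question 9.1). Building on \cite{im}, Debarre and Kuznetsov identified these periods with those of double EPW sextics (\cite{dk1}, \cite{dk2}), and a theorem of O'Grady then shows that they do avoid the three loci (\cite{ogp}).

Our main result, Theorem \ref{main}, describes the period map on singular fourfolds as well. {\em The periods of the fourfolds with at most simple singularities fill exactly $\cD\moins(\cD_2\cup\cD_4)$, and the singular points of such a fourfold correspond, with their types, to the irreducible components of the root system of its period point.} The statement cannot be enlarged: the period map is indeterminate at every other fourfold with isolated hypersurface singularities, and wherever it is defined on the space of equations, it avoids $\cD_2\cup\cD_4$. The smooth case is that of the empty root system. It comes out of the first step of the proof, and the rest of the work takes place along $\cD_8$.

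In \S\ref{sfour}, we identify the singular scheme of a fourfold with the scheme of decomposable vectors in its Lagrangian; the set-theoretic link between the two is in \cite{dk1}. We collect in \S\ref{sdom} and \S\ref{slag} what we need on the period domain and on Lagrangians, and we describe the period map of Lagrangians in \S\ref{sper}. The closest earlier results are O'Grady's. He attaches a plane sextic to each decomposable vector, and proves that when all these curves have simple singularities, the Lagrangian is stable and has a period point in $\cD$ (\cite{ogm}, \cite{ogp}); he leaves the image undetermined. We borrow from him the use of the normalization of $\cD_8$, and from Looijenga the comparison of two moduli spaces in codimension 1. The key new point is that the $\Q$-factoriality of that normalization forces a Lagrangian with a period point to have finitely many decomposable vectors. The type of the singularities can then be read from the local structure of $\cD$.

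We prove the main theorem in \S\ref{smain} and use it in \S\ref{sex} to construct fourfolds with prescribed singularities. We end in \S\ref{last} with a question.

\section{Singular fourfolds of degree 10 and index 2}\label{sfour}

We work over $\C$ and follow the notation of \cite{dim}; in particular, $V_k$ is a vector space of dimension $k$. Set $G:=G(2,V_5)$ and let $CG\subset\P(\C\oplus\wedge^2V_5)$ be the cone over $G$, with vertex $v$. Let $\cU$ be the smooth irreducible variety of all pairs $u=(V_9,q)$, where $V_9\subset\C\oplus\wedge^2V_5$ and $q$ is a quadratic form on $V_9$, and set
$$X_u:=CG\cap\P(V_9)\cap(q=0).$$
The smooth fourfolds $X_u$ are the prime Fano fourfolds of degree 10 and index 2. We let $\Us\subset\cU$ be the set of $u$ for which $X_u$ is a fourfold with at most simple singularities. If $v\in X_u$, the tangent space to $X_u$ at $v$ has dimension at least 7, so a fourfold with hypersurface singularities never contains $v$.

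All our root systems are sums of systems $A_n$, $D_n$, $E_n$. The {\em type} of a fourfold with simple singularities is the sum of the root systems of its singular points. The singular scheme of a hypersurface $f=0$ is defined by $f$ and its partial derivatives; it does not change when squares of new variables are added to $f$. For a root system $R$, let $\sT_R$ be the disjoint union of the singular schemes of the simple singularities given by the components of $R$. An isolated hypersurface singularity of given dimension is determined by its singular scheme (\cite{my}). Hence {\em a fourfold $X$ with isolated hypersurface singularities has simple singularities of type $R$ if and only if $\Sing(X)\isom\sT_R$.}

\subsection{The Lagrangian of a fourfold}\label{s21}

Set $V_6:=\C e_0\oplus V_5$ and use a volume form to identify $\wedge^3V_5$ with the dual of $\wedge^2V_5$. The wedge product is a symplectic form on
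$$\wedge^3V_6=(e_0\wedge\wedge^2V_5)\oplus\wedge^3V_5.$$
Let $\LG$ be its Lagrangian Grassmannian. It has dimension 55, its Picard group is generated by the Pl\"ucker class, and $T_A\LG=\Sym^2A^\vee$. For $A\in\LG$, we consider the scheme
$$\Theta_A:=\P(A)\cap G(3,V_6),$$
and we say that $A$ is {\em simple of type $R$} if $\Theta_A\isom\sT_R$ (we allow $R$ to be empty).

Let $\LG^k\subset\LG$ be the locus where $K:=A\cap\wedge^3V_5$ has dimension $k$. It is smooth, with normal space $\Sym^2K^\vee$, and it is isomorphic to the space of pairs $(W,q_W)$, where $W=K^\bot\subset\wedge^2V_5$ has codimension $k$ and $q_W$ is a quadratic form on $W$, by
\begin{equation}\label{eA}
A=\{e_0\wedge w+\xi\mid w\in W,\ \xi\in\wedge^3V_5,\ \xi\vert_W=q_W(w,\cdot)\}.
\end{equation}

We now recall the construction of \cite{im} and \cite{dk1}, \S3. Assume $v\notin X_u$ and let $\mu:V_9\to\wedge^2V_5$ be the projection. Since $q$ is non-degenerate on the kernel of $\mu$, the formula
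$$a(u):=\{e_0\wedge\mu(z)+\xi\mid z\in V_9,\ \xi\in\wedge^3V_5,\ \xi\circ\mu=q(z,\cdot)\}$$
defines a morphism $a$ from this open subset of $\cU$ to $\LG$. The $q$-orthogonal of the kernel of $\mu$ maps isomorphically onto $W:=\mu(V_9)$. This gives a form $q_W$ on $W$, and $a(u)$ is the Lagrangian (\ref{eA}). Set $M:=G\cap\P(W)$. There are two cases:
\begin{itemize}
\item if $v\notin\P(V_9)$, then $k=1$ and $X_u\isom M\cap(q_W=0)$;
\item if $v\in\P(V_9)$ (the Gushel case), then $k=2$ and $X_u$ is the double cover of $M$ with equation $t^2+q_W=0$.
\end{itemize}
On each of these two strata, $a$ is a smooth surjection onto $\LG^k$.

\subsection{The singular scheme}
Decomposable vectors are always understood to be non-zero.

\begin{lemm}\label{lsing}
Assume $v\notin X_u$ and set $A:=a(u)$ and $K:=A\cap\wedge^3V_5$. Then $X_u$ is a fourfold with isolated singularities if and only if $K$ contains no decomposable vectors and $\Theta_A$ is finite. In that case, $X_u$ has hypersurface singularities and the schemes $\Sing(X_u)$ and $\Theta_A$ are isomorphic.
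\end{lemm}

\begin{proof}
Let $\widehat G$ and $\widehat M$ be the punctured affine cones over $G$ and $M$. The conormal space to $\widehat G$ at $w$ is $V_5\wedge w\subset\wedge^3V_5$.

Suppose that $\xi\in K$ spans $\wedge^3V_3$. We may take $\xi$ as one of the two linear equations of $X_u$ in the smooth sevenfold $CG\moins\{v\}$. It vanishes, together with its differential, along the 3-dimensional cone over $\P(\wedge^2V_3)$. The other two equations cut out in this cone a set of positive dimension, and $X_u$ is not smooth of dimension 4 at any of its points.

Suppose now that $K$ contains no decomposable vectors. Then $\P(W)$ is transverse to $G$ and $M$ is smooth of dimension $6-k$. The decomposable vectors outside $\wedge^3V_5$ are the $e_0\wedge w+\xi$, with $w\in\widehat G$ and $\xi\in V_5\wedge w$; they form the conormal bundle of $\widehat G$. We intersect this bundle with (\ref{eA}). The equations $w\in W$ restrict it to $\widehat M$, where, by transversality, $\xi\mapsto\xi\vert_W$ identifies it with the conormal bundle of $\widehat M$ in $W$. The remaining equations determine $\xi$ and say that $q_W(w,\cdot)$ is conormal to $\widehat M$. So the punctured cone over $\Theta_A$ is $\C^*$-equivariantly isomorphic to the zero scheme of $d(q_W\vert_{\widehat M})$.

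In a local trivialization of $\widehat M\to M$ with fiber coordinate $s$, we have $q_W=s^2f$, where $f$ is a function on $M$. Hence $\Theta_A$ is isomorphic to the subscheme $f=df=0$ of $M$. Since $X_u$ has local equation $f=0$ or $t^2+f=0$, the lemma follows.
\end{proof}

\subsection{Fourfolds with a given Lagrangian}

\begin{lemm}\label{ltr}
Let $A\in\LG^k$ and assume that $K$ contains no decomposable vectors. Then $k\le3$, and the map $\mathfrak{sl}(V_6)\to T_A\LG\to\Sym^2K^\vee$ is surjective if $k\le2$, and has rank at least $3$ if $k=3$.
\end{lemm}

\begin{proof}
We have $k\le3$ because $G(3,V_5)$ has codimension 3. For $\varphi\in V_5^\vee$, the endomorphism which kills $e_0$ and sends $y\in V_5$ to $\varphi(y)e_0$ induces, up to sign, the form $\xi\mapsto\xi\wedge\iota_\varphi\xi$ on $K$. These forms are the Pl\"ucker equations of $G(3,V_5)$, so they have no common zero on $\P(K)$ and the rank is at least $k$. The morphism $\P(K)\to\P(V_5)$ that they define sends $\xi$, viewed as a skew form of rank 4 on $V_5$, to its kernel. It is injective, since any pencil of skew forms on a 4-dimensional space has a degenerate member. When $k=2$, the linear system of degree 2 that defines it must therefore be complete.
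\end{proof}

Let $\cU'\subset\cU$ be the open set where $v\notin\P(V_9)$ and $K$ contains no decomposable vectors. Its complement has codimension 2 and, by Lemma \ref{ltr},
\begin{equation}\label{esm}
\SL(V_6)\times\cU'\longrightarrow\LG,\quad(g,u)\longmapsto g\,a(u),\quad\hbox{is a smooth morphism.}
\end{equation}

We now let the hyperplane $V_5$ vary. Let $Y_A\subset\P(V_6^\vee)$ be the locus of hyperplanes $V'_5$ such that $A\cap\wedge^3V'_5\ne0$ (the dual EPW sextic). It is the zero scheme of a determinant, which is a section of $\cO(6)$. Let $Y_A^0\subset Y_A$ be the open subset where $A\cap\wedge^3V'_5$ has dimension at most 2 and contains no decomposable vectors.

\begin{lemm}\label{lY}
If $\Theta_A$ is finite, $Y_A$ is an irreducible sextic hypersurface, $Y_A^0$ is non-empty, and $A$ is in the image of the morphism {\rm(\ref{esm})}.
\end{lemm}

\begin{proof}
The hyperplanes that contain some $V_3\in\Theta_A$ form finitely many 2-planes. Apply Lemma \ref{ltr} at the other points of $Y_A$. Where $\dim(A\cap\wedge^3V'_5)=1$, the scheme $Y_A$ is a smooth hypersurface, and the locus where this dimension is larger has codimension at least 3 in $\P^5$. Thus $Y_A$ is a hypersurface whose singular locus has dimension at most 2, hence is irreducible. If $gV_5$ is a general point of $Y_A$, we have $g^{-1}A\in a(\cU')$.
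\end{proof}

\section{The period domain}\label{sdom}

We recall some facts from \cite{dim}, \S5 and \S6.1. The vanishing cohomology lattice is $\Lambda:=2E_8\oplus2U\oplus2A_1$; it is the even sublattice of $I_{20,2}$. Let $\Omega^+$ be one of the two components of
$$\Omega:=\{\omega\in\P(\Lambda\otimes\C)\mid\omega\cdot\omega=0,\ \omega\cdot\bar\omega<0\}$$
and let $\widetilde O(\Lambda)$ be the group of isometries that act trivially on $\Lambda^\vee/\Lambda$. The quotient $\cD:=\widetilde O(\Lambda)\backslash\Omega$ is an irreducible, normal, $\Q$-factorial, quasi-projective variety. The periods of smooth fourfolds define a rational map
$$\wp:\cU\dra\cD.$$
The special locus $\cD_d$ is the image of the hyperplanes $y^\bot$, where $y$ is primitive in $\Lambda^\vee$ and $y^2=d/4$. The loci $\cD_4$ and $\cD_8$ are irreducible and $\cD_2$ has two components. Set
$$\cD^\circ:=\cD\moins(\cD_2\cup\cD_4).$$
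Let $x\in\cD$ be the image of $\omega\in\Omega^+$. The lattice $\Lambda^\vee\cap\omega^\bot$ is positive definite, and the {\em root system of $x$} is
$$R_x:=\{r\in\Lambda\mid r^2=2,\ r\cdot\omega=0\}.$$
The squares of elements of $\Lambda^\vee\moins\Lambda$ are $\frac12$ or $1$ modulo 2. Therefore,
\begin{equation}\label{ecirc}
x\in\cD^\circ\iff\hbox{all $y\in\Lambda^\vee\cap\omega^\bot$ with $0<y^2\le2$ are in $R_x$.}
\end{equation}
A point $x\in\cD^\circ$ is in $\cD_8$ if and only if $R_x$ is non-empty.

\subsection{The Picard group}
Similar computations for quotients by the full orthogonal group can be found in \cite{lo}.

\begin{lemm}\label{lpic}
The vector space $\Pic(\cD)\otimes\Q$ has dimension at most $4$.
\end{lemm}

\begin{proof}
Since $\Lambda$ contains $2U$, this space is spanned by Heegner divisors (\cite{blmm}, \S8). By Borcherds' modularity theorem (\cite{bor}, \cite{mcg}), its dimension is then at most that of the space of holomorphic modular forms of weight $11$ for the Weil representation of the discriminant form of $\Lambda$. This representation is $\rho\otimes\rho$, where $\rho$ is the type of the theta series of $A_1$,
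$$\theta=\Bigl(\sum_{n\in\Z}{\sf q}^{n^2},\sum_{n\in\Z}{\sf q}^{(n+1/2)^2}\Bigr),\qquad{\sf q}=e^{2i\pi\tau},$$
which has weight $\frac12$. The Serre derivative $\theta':={\sf q}\,d\theta/d{\sf q}-\frac1{24}E_2\theta$ has type $\rho$ and weight $\frac52$. The form $\det(\theta,\theta')=\frac12{\sf q}^{1/4}+\cdots$ has weight 3, so it has no zeros on the upper half-plane, by the valence formula. Any form of weight 11 and type $\rho\otimes\rho$ can thus be written as
$$f_1\,\theta\otimes\theta+f_2\,\theta\otimes\theta'+f_3\,\theta'\otimes\theta+f_4\,\theta'\otimes\theta',$$
where the $f_i$ are holomorphic and modular for $\SL(2,\Z)$, of weights 10, 8, 8, 6. The matrix $(\theta,\theta')$ is the product of ${\rm diag}(1,{\sf q}^{1/4})$ and an invertible matrix over $\C[[{\sf q}]]$, hence $f_i=O(|{\sf q}|^{-1/2})$ and the $f_i$ are holomorphic at infinity. Each of them lies in a one-dimensional space.
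\end{proof}

\subsection{The local structure}
Let $x\in\cD^\circ$ and let $\gW\subset\widetilde O(\Lambda)$ be the Weyl group of $R_x$. The germ
$$B_x:=(\Omega^+,\omega)/\gW$$
is smooth by Chevalley's theorem. Let $\Delta_x\subset B_x$ be the reduced inverse image of $\cD_8$.

\begin{lemm}\label{lloc}
The finite map $B_x\to(\cD,x)$ is \'etale in codimension $1$. The scheme-theoretic fiber of the normalization of $\Delta_x$ over the origin is isomorphic to $\sT_{R_x}$.
\end{lemm}

\begin{proof}
Suppose that $g\ne\pm1$ in $\widetilde O(\Lambda)$ fixes pointwise a hypersurface through $\omega$. It has an eigenspace of dimension 21, so $\pm g$ is the reflection in a primitive vector $r\in\Lambda\cap\omega^\bot$. This reflection is in $\widetilde O(\Lambda)$, because $-1$ is. Applying it to $y\in\Lambda^\vee$ with $y\cdot r=1$, we get $2r/r^2\in\Lambda$, hence $r\in R_x$. This proves the first statement.

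The hypersurface $\Delta_x$ is the image of the mirrors of $\gW$. For each component $R_i$ of $R_x$, let $B_i$ be the quotient of its complex span by its Weyl group and let $\Delta_i\subset B_i$ be the branch divisor. Then $B_x$ is the product of the germs $B_i$ and a smooth germ, and $\Delta_x$ is the union of the inverse images of the $\Delta_i$. By Brieskorn's theorem (\cite{slo}, \S8), $B_i$ is the base of the miniversal deformation of the simple singularity of type $R_i$, and $\Delta_i$ is its discriminant. The critical space of that deformation is smooth and is the normalization of $\Delta_i$ (\cite{icis}, Chapter 4). Its fiber over the origin is $\sT_{R_i}$ by definition, and the second statement follows.
\end{proof}

\section{Special Lagrangians}\label{slag}

\subsection{Lagrangians with decomposable vectors}
The variety
$$\tS:=\{(A,V_3)\in\LG\times G(3,V_6)\mid\wedge^3V_3\subset A\}$$
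is a bundle over $G(3,V_6)$ whose fiber is the Lagrangian Grassmannian of an 18-dimensional space. It is smooth and irreducible of dimension 54. The projection $\pi:\tS\to\LG$ has scheme-theoretic fibers $\Theta_A$ and is birational onto an irreducible divisor $\Sigma$ (\cite{ogp}, \S1). Let $\ell$ and $h$ be the pull-backs to $\tS$ of the Pl\"ucker classes of $\LG$ and $G(3,V_6)$.

The affine tangent space $T_{V_3}:=\wedge^2V_3\wedge V_6$ to $G(3,V_6)$ is Lagrangian. The locus
$$E:=\{(A,V_3)\in\tS\mid\dim(A\cap T_{V_3})\ge2\}$$
where $\pi$ is not an immersion cuts out a Schubert divisor in each fiber of $\tS\to G(3,V_6)$, hence is an irreducible divisor.

We will use O'Grady's criterion for stability under $\SL(V_6)$ (\cite{ogm}, Corollary 2.5.1): {\em if $\Theta_A$ is finite and $\dim(A\cap T_{V_3})\le2$ for all $V_3\in\Theta_A$, then $A$ is stable.}

\begin{lemm}\label{lE}
A positive multiple of $E$ has class $\ell+2h$. The set of $(A,V_3)$ such that $\Theta_A$ is infinite or $A$ is not stable has codimension at least $2$ in $\tS$.
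\end{lemm}

\begin{proof}
The divisor $E$ is the degeneracy locus of the pairing between the rank-9 bundles $A/\wedge^3V_3$ and $T_{V_3}/\wedge^3V_3$, whose first Chern classes are $h-\ell$ and $6h-9h$. This gives its class. Since $h$ and $\ell$ are nef, we have $(\ell+2h)\ell^{53}\ge\ell^{54}>0$, so $\pi$ does not contract $E$. As $\pi$ is an immersion elsewhere, the image of every divisor of $\tS$ has dimension 53.

The set of $A$ with $\Theta_A$ infinite has dimension at most 52, because $\pi$ is birational onto $\Sigma$. The condition $\dim(A\cap T_{V_3})\ge3$ has codimension 3 in $\tS$. By O'Grady's criterion, the image of the set in the statement has dimension at most 52, so this set contains no divisor.
\end{proof}

\subsection{Lagrangians with automorphisms}

\begin{lemm}\label{lGm}
If a non-trivial one-parameter subgroup of $\SL(V_6)$ fixes $A\in\LG$, then $A$ contains a decomposable eigenvector of non-zero weight.
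\end{lemm}

\begin{proof}
The spaces $F_+,F_-\subset\wedge^3V_6$ of highest and lowest weights are dual to each other, and these weights are non-zero. Since $A$ is a graded Lagrangian, $A\cap F_-$ is the annihilator of $A\cap F_+$. Inverting the parameter if necessary, we may assume $\dim(A\cap F_+)\ge\frac12\dim(F_+)$.

We have $F_+=\det(V')\otimes\wedge^jV''$, where $V''\subset V_6$ is a weight space, of dimension at most 5, and $V'$ is the sum of the spaces of higher weights. The decomposable vectors in $F_+$ form the Grassmannian $G(j,V'')$. It is all of $\P(F_+)$, or a quadric in $\P^5$, or a sixfold in $\P^9$. In each case, it meets $\P(A\cap F_+)$.
\end{proof}

\begin{lemm}\label{lfin}
Let $g\in\SL(V_6)$ be a non-scalar element of finite order. The set of Lagrangians fixed by some conjugate of $g$ has codimension at least $2$ in $\LG$.
\end{lemm}

\begin{proof}
Let $F_\zeta\subset\wedge^3V_6$ be the eigenspaces of $g$ and let $d_\zeta$ be their dimensions. A fixed Lagrangian is given by Lagrangians in $F_1$ and $F_{-1}$, and by a subspace of $F_\zeta$ for each of the other pairs $\{\zeta,\zeta^{-1}\}$. The fixed locus therefore has dimension at most $5+\frac18\sum d_\zeta^2$. Let $(\epsilon_1,\dots,\epsilon_6)$ be a basis of $V_6$ made of eigenvectors.

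If $\epsilon_1,\epsilon_2,\epsilon_3$ can be chosen with distinct eigenvalues, the 18 basis vectors $\epsilon_{ijk}$ other than $\epsilon_{123}$ and $\epsilon_{456}$ fall into six triples, each with three distinct eigenvalues. Hence $d_\zeta\le8$ and $\sum d_\zeta^2\le8^2+8^2+4^2$. The fixed locus has dimension at most 23, and the conjugacy class at most 30.

Otherwise, $g$ has two eigenvalues, say those of $\epsilon_1$ and $\epsilon_2$. The six pairs $\{\epsilon_{1jk},\epsilon_{2jk}\}$, for $3\le j<k$, show that $d_\zeta\le14$, hence $\sum d_\zeta^2\le14^2+6^2$. The fixed locus has dimension at most 34, and the conjugacy class at most 18. In both cases, the total is at most 53.
\end{proof}

\section{The period map for Lagrangians}\label{sper}

The periods of double EPW sextics define an $\SL(V_6)$-invariant rational map $\gp:\LG\dra\cD$. We use the following known properties (O'Grady writes $\mathbb S'_2\cup\mathbb S''_2$, $\mathbb S_4$, and $\mathbb S_2^\star$ for $\cD_2$, $\cD_4$, and $\cD_8$).
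\begin{itemize}
\item[(P1)] The map $\gp$ is regular on $\LG\moins\Sigma$ and induces an open embedding of $(\LG\moins\Sigma)/\!/\SL(V_6)$ into $\cD^\circ\moins\cD_8$ (\cite{ogp}, Theorem 1.3).
\item[(P2)] It is regular at a general point of $\Sigma$ and maps $\Sigma$ dominantly to $\cD_8$ (\cite{ogp}, see \S1; compare \cite{dim}, \S7.6).
\item[(P3)] We have $\wp=\gp\circ a$ as rational maps (\cite{dk2}, \S5).
\end{itemize}
For (P3), one may have to compose $\gp$ with the involution $r_\cD$ of \cite{dim}, \S6.1. This does not affect (P1) or (P2).

\begin{theo}\label{tlag}
The domain of definition $\LG^\circ$ of $\gp:\LG\dra\cD$ is the set of simple Lagrangians. They are all stable, and $\gp$ induces an isomorphism
$$\LG^\circ/\SL(V_6)\isom\cD^\circ.$$
If $A\in\LG^\circ$ and $x=\gp(A)$, then $A$ has type $R_x$, and $\gp$ lifts to a submersion $(\LG,A)\to B_x$ whose central fiber is the germ of the orbit of $A$.
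\end{theo}

\begin{proof}
{\em Step 1: the embedding in {\rm(P1)} is onto.} Since $\Sigma$ is ample, the image of this embedding is affine, so its complement in the normal variety $\cD$ is a union of prime divisors $Z_1,\dots,Z_m$. A rational function whose divisor is supported on the $Z_i$ pulls back to a unit on $\LG\moins\Sigma$, which is constant because $\Sigma$ is irreducible. The $Z_i$ are therefore independent in $\Pic(\cD)\otimes\Q$, and $m\le4$ by Lemma \ref{lpic}. So they are the four components of $\cD_2\cup\cD_4\cup\cD_8$.

\smallskip
{\em Step 2: $\gp$ is a good quotient $\LG^\circ\to\cD^\circ$.} Since $\cD_2\cup\cD_4$ supports an effective Cartier divisor, its inverse image in $\LG^\circ$ is empty or of pure codimension 1. By (P1) and (P2), it is empty. These properties also show that $\gp^{-1}(\cD_8)=\Sigma\cap\LG^\circ$ as sets and that $\LG\moins\LG^\circ$ has codimension at least 2.

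Embed the Baily--Borel compactification $\overline\cD$ in a projective space. Then $\cD^\circ$ is covered by affine open sets $\overline\cD_s=(s\ne0)$, where $s$ is a form of positive degree that vanishes on $\overline\cD\moins\cD^\circ$. The pull-back of $s$ extends to an invariant section $\tilde s$ of a line bundle on $\LG$, which is ample since $\gp$ is not constant. The set $\LG_{\tilde s}$ is affine, and $\gp$ maps it to the affine variety $\overline\cD_s$ outside a subset of codimension 2, hence everywhere. So $\gp^{-1}(\overline\cD_s)=\LG_{\tilde s}$.

By Step 1, an invariant regular function on $\LG_{\tilde s}$ comes from a regular function $f$ on $\overline\cD_s\moins\cD_8$. By (P2), a pole of $f$ along $\cD_8\cap\overline\cD_s$ would give a pole along $\Sigma\cap\LG_{\tilde s}$. Hence $\overline\cD_s=\LG_{\tilde s}/\!/\SL(V_6)$. This shows that $\gp:\LG^\circ\to\cD^\circ$ is the restriction of the GIT quotient map to a saturated open subset of the semistable locus. In particular, it is affine and surjective.

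\smallskip
{\em Step 3: if $A\in\LG^\circ$, then $\Theta_A$ is finite and $A$ is stable.} Let $N$ be the normalization of $\cD_8\cap\cD^\circ$. It is open in an arithmetic quotient of a hyperplane section of $\Omega^+$, hence is $\Q$-factorial. The smooth variety $\tS^\circ:=\pi^{-1}(\LG^\circ)$ dominates $\cD_8$, so $\gp\circ\pi$ lifts to an invariant morphism $\psi:\tS^\circ\to N$. We claim that
\begin{equation}\label{eclaim}
\cO_{\tS^\circ}(nh)\in\psi^*\Pic(N)\quad\hbox{for some }n>0.
\end{equation}

Let $\Sigma'\subset\Sigma\cap\LG^\circ$ be the open set of stable Lagrangians with $\Theta_A$ finite and set $\tS':=\pi^{-1}(\Sigma')$. By Step 2, $\gp(\Sigma')$ is open in $\cD_8$ and is a geometric quotient of $\Sigma'$. The map $\tS'\to\Sigma'$ is finite and birational, so $\tS'$ also has a geometric quotient, which is normal, and finite and birational over $\gp(\Sigma')$. This quotient is therefore an open subset $N'$ of $N$, and the quotient map is $\psi$.

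The invariant divisor $E\cap\tS'$ is the inverse image of a (possibly empty) divisor of $N'$. Its closure in $N$ supports an effective Cartier divisor, whose pull-back to $\tS^\circ$ has the same support as $E$ on $\tS'$. By Lemma \ref{lE}, $\tS^\circ\moins\tS'$ has codimension at least 2, so this pull-back is a positive multiple of $E\cap\tS^\circ$. Thus, on $\tS^\circ$, a positive multiple of $\ell+2h$ comes from $N$. So does a positive multiple of $\ell$, by Step 2, and (\ref{eclaim}) follows.

Let $A\in\LG^\circ$. The projective scheme $\Theta_A\subset\tS^\circ$ has finite image in $N$, and $h$ is ample on it. By (\ref{eclaim}), it contains no curves, hence is finite.

Since $\SL(V_6)$ has no non-trivial characters, a line bundle on $\tS^\circ$ has at most one linearization (\cite{git}, Proposition 1.4). By (\ref{eclaim}), the stabilizer of any $(A,V_3)\in\tS^\circ$ therefore acts trivially on $(\wedge^3V_3)^{\otimes n}$. Lemma \ref{lGm} then shows that no point of $\LG^\circ$ is fixed by a non-trivial one-parameter subgroup. The stabilizers of closed orbits in the affine varieties $\LG_{\tilde s}$ are reductive (Matsushima), hence finite. These orbits have maximal dimension, so they lie in the boundary of no other orbit. Consequently, all points of $\LG^\circ$ are stable and the quotient is geometric.

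\smallskip
{\em Step 4: any $A\in\LG^\circ$ is simple of type $R_x$, where $x=\gp(A)$.} Let $H\subset\PGL(V_6)$ be the finite stabilizer of $A$. By Luna's slice theorem (\cite{luna}), there is a smooth $H$-invariant germ $S\subset\LG$ of dimension 20, transverse to the orbit at $A$, such that $S/H\isom(\cD,x)$. By Lemma \ref{lfin}, $H$ acts freely in codimension 1 on $S$.

We now have two finite covers $S$ and $B_x$ of $(\cD,x)$ which are smooth, and \'etale in codimension 1 (Lemma \ref{lloc}). Both restrict to the universal cover of the smooth locus of that germ, so they are isomorphic over $(\cD,x)$ (\cite{pri}). Since $(\LG,A)\isom(\PGL(V_6),1)\times S$, we obtain the submersion $(\LG,A)\to B_x$ of the theorem.

Near $A$, the divisor $\Sigma$ is the inverse image of $\Delta_x$ by this submersion. By Step 3, the birational morphism $\tS^\circ\to\Sigma\cap\LG^\circ$ is finite, so it is the normalization. Normalization commutes with smooth base change, and Lemma \ref{lloc} gives $\Theta_A\isom\sT_{R_x}$.

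\smallskip
{\em Step 5: any simple Lagrangian $A$ is in $\LG^\circ$.} By Lemma \ref{lY}, we may assume $A=a(u)$, with $u\in\cU'$. By Lemma \ref{lsing}, $X_u$ has simple singularities. We recall the usual argument that shows that $\wp$ is regular at $u$.

Let $\mathscr B\subset\cU'$ be a small ball around $u$ and let $\mathscr B^*$ be the part over which the fourfolds are smooth. The monodromy over $\mathscr B^*$ can be realized by diffeomorphisms supported in the Milnor fibers. It preserves the image of the Milnor lattices in the middle cohomology and is trivial on its orthogonal. These lattices are definite, since the singularities are simple and the dimension is even, so the monodromy group is finite. The corresponding cover of $\mathscr B^*$ extends to a normal finite cover $\widetilde{\mathscr B}\to\mathscr B$. Realize $\Omega^+$ as a bounded convex domain. The lifted period map extends to $\widetilde{\mathscr B}$ by Riemann's theorem, and still takes its values in $\Omega^+$ by the maximum principle. It descends to a holomorphic map $\mathscr B\to\cD$, so $\wp$ is regular at $u$.

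By (P3), the composition of $\gp$ with the smooth morphism (\ref{esm}) is regular at $(1,u)$. Hence $\gp$ is regular at $A$.
\end{proof}

\section{The image of the period map}\label{smain}

\begin{theo}\label{main}
The period map $\wp:\cU\dra\cD$ has the following properties.
\begin{itemize}
\item[\rm a)] It is regular on $\Us$, and $\wp(\Us)=\cD\moins(\cD_2\cup\cD_4)$.
\item[\rm b)] If $u\in\Us$ and $x=\wp(u)$, the singularities of $X_u$ have type $R_x$, and $\wp$ lifts to a submersion $(\cU,u)\to B_x$. In particular, $X_u$ is smooth if and only if $x\notin\cD_8$.
\item[\rm c)] The fourfolds with at most simple singularities and given period point $x=\gp(A)$ are parametrized by the dense open subset $Y_A^0$ of the irreducible sextic $Y_A\subset\P^5$.
\item[\rm d)] Wherever $\wp$ is regular, its value is outside $\cD_2\cup\cD_4$. If $X_u$ is a fourfold with isolated hypersurface singularities which are not all simple, $\wp$ is not regular at $u$.
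\end{itemize}
\end{theo}

\begin{proof}
If $u\in\Us$, the Lagrangian $a(u)$ is simple, of the same type as $X_u$ (Lemma \ref{lsing}). By (P3) and Theorem \ref{tlag}, $\wp$ is regular at $u$, its value $x$ is in $\cD^\circ$, and the type is $R_x$. Conversely, any $x\in\cD^\circ$ is the period point of a simple Lagrangian, whose orbit meets $a(\cU')$ by Lemma \ref{lY}. The corresponding fourfold has simple singularities by Lemma \ref{lsing}. This proves a).

The restriction of $a$ to the stratum of $u$ is a submersion onto $\LG^1$ or $\LG^2$ (\S\ref{s21}), which is transverse to the orbit of $a(u)$ by Lemma \ref{ltr}. The composition of $a$ with the submersion of Theorem \ref{tlag} is therefore a submersion. This proves b).

By Theorem \ref{tlag} and Lemma \ref{lsing}, the fourfolds in c) are those whose Lagrangian is $g^{-1}A$, for some $g\in\SL(V_6)$ with $gV_5\in Y^0_A$. The stabilizer of $V_5$ acts on the pairs $(W,q_W)$ by automorphisms of $V_5$, by rescaling $q_W$, and by adding Pl\"ucker quadrics to it. So the isomorphism class of the fourfold only depends on $gV_5$, which proves c).

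For d), note that $\gp:\LG^\circ\to\cD$ is an affine morphism, because $\LG^\circ\to\cD^\circ$ is, and $\cD^\circ$ is the complement of a Cartier divisor. The set $\LG\moins\LG^\circ$ is invariant and has codimension at least 2. By (\ref{esm}), the complement of $\cU'\cap a^{-1}(\LG^\circ)$ in $\cU$ also has codimension at least 2. Assume that $\wp$ is regular at $u$ and let $\mathscr V\subset\cD$ be an affine neighborhood of $\wp(u)$. Outside a subset of codimension 2, $a$ maps the smooth variety $\wp^{-1}(\mathscr V)$ to the affine variety $\gp^{-1}(\mathscr V)$, hence it extends to a morphism between them. It follows that $\wp(u)\in\cD^\circ$ and, when $v\notin X_u$, that $a(u)$ is simple. We conclude with Lemma \ref{lsing}.
\end{proof}

The proof determines the whole domain of definition of $\wp$: it is the set of points where the rational map $a$ is regular and has a simple Lagrangian as its value.

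\section{Construction of singular fourfolds}\label{sex}

We say that a root system $R$ {\em occurs} if it is the type of $X_u$ for some $u\in\Us$. We use the same letter for the lattice that it spans and set $R_\Q:=R\otimes\Q$.

\begin{coro}\label{cconf}
A root system $R$ occurs if and only if there is an embedding of lattices $R\subset\Lambda$ such that the only non-zero vectors of square at most $2$ in $R_\Q\cap\Lambda^\vee$ are the roots of $R$. In that case, $R$ has rank at most $20$, and all systems obtained by removing vertices from its Dynkin diagram also occur.
\end{coro}

\begin{proof}
The condition is necessary by Theorem \ref{main} and (\ref{ecirc}). If it holds, a very general $\omega\in\Omega^+\cap R^\bot$ satisfies $\Lambda^\vee\cap\omega^\bot=R_\Q\cap\Lambda^\vee$. Its image $x$ is in $\cD^\circ$ and $R_x=R$, so Theorem \ref{main} applies. The bound on the rank comes from the signature of $\Lambda$. Finally, a root in the rational span of a set of simple roots belongs to the subsystem that they generate.
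\end{proof}

\begin{prop}
A simple singularity appears on some $X_u$, with $u\in\Us$, if and only if its Milnor number is at most $20$; it can then be taken to be the only singular point. There is a fourfold $X_u$ whose singularities are exactly $n$ nodes if and only if $n\le20$.
\end{prop}

In terms of Lagrangians, the bound of 20 points is due to O'Grady (\cite{ogi}), and an example that attains it was found in \cite{dgkkw}. We give a lattice construction.

\begin{proof}
By Corollary \ref{cconf}, it is enough to show that $E_8$, $D_{20}$, $A_{20}$, and $20A_1$ occur. For $E_8$, use a direct summand of $\Lambda$. For the next two, recall that any unimodular lattice of signature $(20,2)$ is isometric to $I_{20,2}$, and note that $\Lambda^\vee\moins I_{20,2}$ consists of the halves of the characteristic vectors.

{\em The system $R=D_{20}$.} Add to $D_{20}$ a half-spin vector, of square 5. We get a unimodular lattice $D_{20}^+$ whose only non-zero vectors of square at most 2 are the roots of $D_{20}$. Write $I_{20,2}=D_{20}^+\oplus I_{0,2}$. A characteristic vector has non-zero component in $I_{0,2}$, so $R_\Q\cap\Lambda^\vee=D_{20}^+$.

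{\em The system $R=A_{20}$.} Its discriminant group is cyclic of order 21, with a generator of square $4^2\cdot\frac{20}{21}\equiv\frac5{21}\pmod\Z$. The lattice $T$ with matrix $\left(\begin{smallmatrix}-5&-2\\-2&-5\end{smallmatrix}\right)$ has the same group, with a generator of square $-\frac5{21}$. Gluing these generators gives a unimodular overlattice of $R\oplus T$, hence a primitive embedding $R\subset\Lambda$. The group $(R_\Q\cap\Lambda^\vee)/R$ embeds both in $R^\vee/R$ and in $\Lambda^\vee/\Lambda$, of orders 21 and 4, so it is trivial.

{\em The system $R=20A_1$.} Let $r_1,\dots,r_{24}$ be orthogonal vectors of square 2. The vectors $\frac12\sum c_ir_i$, where $c\in\Z^{24}$ reduces modulo 2 to a word of the Golay code, form an even unimodular lattice (\cite{cs}, Chapter 16). Let $P$ be the orthogonal of $r_{21},\dots,r_{24}$ in this lattice. Its dual $P^\vee$ is obtained by forgetting the last four coordinates, and these coordinates identify $P^\vee/P$ with $\F_2^4$, a word of weight $j$ having square $-j/2$ modulo 2. The words $\gamma_1,\dots,\gamma_4$ of weight 3 form an orthogonal basis and have square $\frac12$.

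Glue $\gamma_3$ and $\gamma_4$ to the generators of the discriminant groups of two copies of $\langle-2\rangle$. We get an even lattice with the signature and the discriminant form of $\Lambda$, hence isometric to $\Lambda$ (\cite{nik}, Corollary 1.13.3). With $R=\langle r_1,\dots,r_{20}\rangle$, the lattice $R_\Q\cap\Lambda^\vee$ consists of the elements of $P^\vee$ with class in $\langle\gamma_1,\gamma_2\rangle$, and these classes have weight at most 3. Non-zero Golay words have weight at least 8. So an element of $R_\Q\cap\Lambda^\vee$ outside $R$ has at least five odd coordinates $c_i$, with $i\le20$, and its square is at least $\frac52$.
\end{proof}

\begin{rema}
The bound on the rank is not the only restriction: $R=2E_8+4A_1$ does not occur. Indeed, every class in $R^\vee/R$ contains a vector of square at most 2, so we would have $R_\Q\cap\Lambda^\vee=R$. The generators of $4A_1$ would then define four independent linear forms $\Lambda\to\F_2$ that vanish on $R$, whereas $\Lambda/R\isom\Z^2$.
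\end{rema}

\section{An open question}\label{last}

By Theorem \ref{main}, fourfolds with simple singularities account for all of $\cD\moins(\cD_2\cup\cD_4)$, and allowing worse intersections in the cone $CG$ produces no new period points. We have no geometric interpretation of the remaining points in terms of Fano fourfolds.

\begin{ques}
Are the points of $\cD_2$ and $\cD_4$ the periods of singular Fano degenerations of these fourfolds which are not of the form $X_u$?
\end{ques}

\end{document}
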